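# MINIMIZING THE SKYRME ENERGY ON SURFACES: THE REGULARITY PROBLEM

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper settles the regularity problem for minimizers of the two dimensional Skyrme energy. We consider maps $u$ from a Riemannian surface $\Sigma$ to a closed Riemannian manifold $N$, and the functional

$$E(u)=\int_\Sigma\Big(\tfrac12|du|^2+\tfrac12J^2+V(u)\Big)\,dA,$$

where $J=|\Lambda^2du|$ is the area element of $u$ and $V$ is a smooth function on $N$. We show that every locally minimizing map is smooth at every point (Theorem 7.1). There is no restriction on the energy of the map, or on the dimension, curvature or topology of $N$. When $\Sigma$ is closed, we deduce that each homotopy class of maps contains a smooth minimizer (Theorem 7.2). The corresponding statement for the Dirichlet energy already fails for maps of degree one from a torus to $S^2$ [EW].

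The case of greatest physical interest is $\Sigma=\mathbb R^2$, $N=S^2$. This is the baby Skyrme model [PSZ], and its minimizers of given degree are called baby skyrmions. Their existence in degree one was proved by Lin and Yang [LY] under a condition on the coupling constants (see also [LZ]). The maps so obtained have finite energy, but to our knowledge it has remained open whether such minimizers are classical solutions. We show that they are (Corollary 7.3). A regularized version of the model has recently been studied by Woodward [Wo].

General theory does not decide the question, since the integrand is polyconvex but not convex. For the model integral $\int|Du|^2+(\det Du)^2$ on maps into the plane, Fusco and Hutchinson [FH] proved that minimizers are continuous, and smooth off a closed set of measure zero. Guerra and Tione [GT2] have shown that minimizers of smooth strongly polyconvex integrals on a planar domain can in fact be singular. In [GT1] they prove smoothness off a discrete set for stationary maps into the plane, when the integrand is frame indifferent and conformally invariant. The Skyrme energy is not conformally invariant. Moreover, the curvature of $N$ enters the equation for the energy density through a term of the same order as the density itself.

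The technical work has two parts. We first approximate $\frac12J^2$ from below by convex functions $h_k(J)$ of linear growth, and show that the minimizers of the approximate problems are smooth (Theorem 4.1). This rests on an inequality in which the Hopf differential makes up for the lack of convexity wherever the gradient is large (Proposition 3.2). An inequality of this kind for conformally invariant integrands is the basis of [GT1], and the principle goes back to Šverák [Sv]. We then prove a gradient estimate which is independent of $k$ (Proposition 5.1). Both parts use the function $e=\frac12|du|^2+Jh'(J)-h(J)$. Bauman, Owen and Phillips [BOP] found a maximum principle for this function, for classical solutions in plane elasticity. We need a weighted inequality for $e$ which holds for every target and has constants independent of $h$ (Proposition A.1). We do not treat weak solutions which are not minimizing, or domains of dimension three.

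We now describe the equations. Let $g$ be the pullback of the metric of $N$, and let $\operatorname{cof}g=(\operatorname{tr}g)I-g$. In an orthonormal frame the Euler–Lagrange system of $E$ is

$$\sum_{i,j}\nabla_i\big((I+\operatorname{cof}g)_{ij}\,u_j\big)=\nabla V(u).\tag{1.1}$$

It is elliptic in the sense of Legendre–Hadamard. Variations of the domain give the further equation

$$d\big(e-V(u)\big)=\operatorname{div}(\operatorname{cof}g),\qquad e=\tfrac12|du|^2+\tfrac12J^2.$$

The divergence of the right hand side contains no third derivatives of $u$. Thus $\Delta e$ is, up to lower order terms, a quadratic form in the Hessian of $u$. This form is indefinite, but on solutions of (1.1) its negative part is controlled by $|de|^2$.

## 2. Preliminaries

Throughout, $\Sigma$ has no boundary, $N$ is isometrically embedded in $\mathbb R^L$, and $n=\dim N\ge2$. For $u\in W^{1,2}_{loc}(\Sigma,N)$ we write $s=\frac12|du|^2$, so that $0\le J\le s$. We call $u$ *locally minimizing* if each point lies in a disc $D$ such that $E(u,D)$ is finite and $E(u,D)\le E(w,D)$ for all $w\in W^{1,2}(D,N)$ with the same trace. A positive coupling constant in front of $J^2$ can be removed by scaling $V$ and the metric of $\Sigma$.

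By a *truncation* we mean a smooth even function $h$ with $h(0)=0$ and $0\le h''\le1$, such that $h''(t)=0$ for $t\ge t_*$, for some $t_*>0$. We associate to it

$$P(t)=th'(t)-h(t),\qquad e=s+P(J).$$

Fix smooth even functions $\beta,\chi$ which are nonincreasing on $[0,\infty)$ and equal to $1$ on $[0,1]$, with $\beta(t)=t^{-3/2}$ and $\chi(t)=0$ for $t\ge2$. For $k\ge1$ let $h_k$ be the truncation with

$$h_k''(t)=\beta(t/k)\,\chi(t/k^3).$$

Then $h_k(t)=t^2/2$ for $|t|\le k$, and $h_k$ increases with $k$. Since $h_k'$ is concave on $[0,\infty)$, we have $0\le P_k\le h_k$. The factor $\beta$ is included for the sake of the following lemma.

**Lemma 2.1.** *There is a constant $c_0\ge1$, independent of $k$, with the following property. Let $M>0$ and define $\tau>0$ by $\tau+P_k(\tau)=M$. If $0\le J\le s$ and $M/4\le s+P_k(J)\le3M$, then $J\le c_0\tau$ and $s\ge\tau/c_0$.*

*Proof.* Integrating $P_k'=th_k''$, we see that $t+P_k(t)$ is comparable, uniformly in $k$, to $\ell(t)=t+\min\{t^2,k^{3/2}t^{1/2}\}$. We have $\ell(\lambda t)\ge\lambda^{1/2}\ell(t)$ for $\lambda\ge1$. The lemma now follows from $J+P_k(J)\le s+P_k(J)\le s+P_k(s)$. □

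We work in a fixed isothermal chart with metric $\varrho|dx|^2$, where $1\le\varrho\le2$ and $\varrho$ has bounded derivatives. In this chart $D$ is a disc of radius at most one, and $B_r(y)$ is the euclidean disc with center $y$. For a matrix $X$ with columns $X_1,X_2\in\mathbb R^L$ put

$$B(X)=X_1\wedge X_2,\qquad\Phi(X)=\tfrac12\big(|X_1|^2-|X_2|^2\big)-i\langle X_1,X_2\rangle.$$

Thus $\Phi$ is the Hopf differential, and $|B|^2+|\Phi|^2=\frac14|X|^4$. For a truncation $h$, the function $H(B)=h(|B|)$ is smooth and convex. We have $(s+h(J))\,dA=W(x,Du)\,dx$, where

$$W(x,X)=\tfrac12|X|^2+\varrho H(B(X)/\varrho).$$

For fixed $x$ this integrand has the form

$$W(X)=\tfrac12|X|^2+h(|B(X)|),\tag{2.1}$$

with $h(t)$ replaced by the truncation $\varrho h(t/\varrho)$. Since $B$ is a null lagrangian, Jensen's inequality gives

$$\int\big(W(Y+D\phi)-W(Y)\big)\,dx\ge\tfrac12\int|D\phi|^2dx,\qquad\phi\in W^{1,2}_0.\tag{2.2}$$

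Also $0\le W\le C|X|^2$. Hence the functionals

$$E_k(u)=\int\big(s+h_k(J)+V(u)\big)\,dA$$

are weakly lower semicontinuous in $W^{1,2}$ [AF1], and so is $E=\sup_kE_k$.

We will need the following case of the $\varepsilon$-regularity theorem for quasiconvex integrals ([E], [AF2]).

**Proposition 2.2.** *(Evans, Acerbi–Fusco) Let $W$ be as in (2.1). Given $\Lambda$ there is $\varepsilon>0$ with the following property. Suppose $v:B_r\to\mathbb R^n$ minimizes $\int W(Dv)$ for its boundary values, $|Dv|\le\Lambda$, and the mean square oscillation of $Dv$ on $B_r$ is less than $\varepsilon$. Then $v$ is smooth on $B_{r/2}$, and $|D^{j+1}v|\le C_jr^{-j}$ there, with $C_j$ depending only on $j$, $W$ and $\Lambda$.*

In particular, a Lipschitz minimizer is smooth on an open set of full measure. We call the points of this set *regular*.

Now suppose that $u$ minimizes $E$ on $D$. Minimizers need not be unique, so to single out $u$ we introduce the penalty

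$$\mathcal P(w)=\int_D\int_De^{-|x-y|^2}\big\langle(w-u)(x),(w-u)(y)\big\rangle\,dx\,dy.$$

It is continuous on $L^2$. It is positive unless $w=u$, because the Fourier transform of the kernel is positive. Let $u_k$ minimize $E_k(\cdot,D)+\mathcal P$ among maps in $W^{1,2}(D,N)$ with the same trace as $u$.

**Lemma 2.3.** *We have $u_k\to u$ in $L^2(D)$. If $e_k$ denotes the function $s+P_k(J)$ computed for $u_k$, then*

$$\int_De_k\,dA\le E(u,D)+\sup|V|\operatorname{Area}(D).$$

*Proof.* We have $E_k(u_k)+\mathcal P(u_k)\le E_k(u)\le E(u)$. Since $P_k\le h_k$, this gives the inequality. Let $w$ be a weak $W^{1,2}$ limit of a subsequence. Since $E_j\le E_k$ for $j\le k$, lower semicontinuity gives $E_j(w)+\mathcal P(w)\le E(u)$ for each $j$. Hence $E(w)+\mathcal P(w)\le E(u)\le E(w)$, and so $w=u$. □

## 3. The First Variation of Energy

The first variation of $\mathcal P$ at $u_k$ is that of $2\int\langle f_k,w\rangle\,dx$, where $f_k(x)=\int_De^{-|x-y|^2}(u_k-u)(y)\,dy$. Thus $u_k$ is critical, under variations of both target and domain, for

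$$\int_D\big(s+h_k(J)+\mathcal V(x,w)\big)\,dA,\qquad\mathcal V(x,y)=V(y)+2\varrho^{-1}\langle f_k(x),y\rangle.\tag{3.1}$$

The function $\mathcal V$ and all its derivatives are bounded independently of $k$ and $D$.

In this section and the next we fix $k$, write $u,h$ for $u_k,h_k$, and allow constants to depend on $k$. We put $X=Du$ and

$$\Pi=\nabla H(B/\varrho),\qquad p=\varrho P(|B|/\varrho),\qquad S=D_XW.$$

The quantities $\Pi$ and $p$ are bounded, and

$$\langle S,Y\rangle=\langle X,Y\rangle+\langle\Pi,\,Y_1\wedge X_2+X_1\wedge Y_2\rangle.\tag{3.2}$$

The columns of $S$ are tangent to $N$. Projecting $u+t\phi$ to $N$ and differentiating in $t$, we therefore obtain

$$\operatorname{div}S=G,\qquad|G|\le C(1+|X|^2),\tag{3.3}$$

where $G$ is a smooth function of $(x,u,Du)$. The stress-energy tensor is $X^TS-WI=\hat\Phi+pI$, where $\hat\Phi$ is the trace free part of $X^TX$. Its divergence is $O(1+|X|)$, by variations of the domain. In complex notation this reads

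$$\partial_{\bar z}\Phi+\partial_zp=G',\qquad|G'|\le C(1+|X|).\tag{3.4}$$

We also use (3.3) in the form

$$\Delta u=\operatorname{div}F+\frac{G}{1+h'(t_*)},\qquad F=X-\frac S{1+h'(t_*)}.\tag{3.5}$$

Where $|B|\ge2t_*$ we have $S=X+h'(t_*)X\operatorname{cof}(X^TX)/|B|$, and hence

$$F=\frac{h'(t_*)}{1+h'(t_*)}\,\frac{X\big((|B|-\frac12|X|^2)I+\hat\Phi\big)}{|B|}.\tag{3.6}$$

If $\lambda_1,\lambda_2$ are the singular values of $X$, this gives $|F|\le\sqrt2|\lambda_1-\lambda_2|\le2|\Phi|^{1/2}$. Where $|B|<2t_*$ we have $|X|^2\le4t_*+2|\Phi|$. In all cases, therefore,

$$|F|\le C(1+|\Phi|)^{1/2}.\tag{3.7}$$

**Lemma 3.1.** *We have $\Phi\in BMO_{loc}(D)$, and $X\in L^q_{loc}(D)$ for every $q<\infty$.*

*Proof.* We begin with Morrey's argument [M]. If $r\int_{\partial B_r}|X|^2$ is small, we compare $u$ on $B_r$ with the projection to $N$ of its harmonic extension. This gives

$$\int_{B_r}|X|^2\le Cr\int_{\partial B_r}|X|^2+Cr^2.$$

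Otherwise the same inequality holds because the total energy is finite. It follows that $u$ is Hölder continuous. Testing (3.3) with $\zeta^2(u-\text{const})$ on small discs now gives a Caccioppoli inequality. By Gehring's lemma [G], $X\in L^q_{loc}$ for some $q>2$.

By (3.4), $\Phi$ is locally the sum of a holomorphic function, the Cauchy transform of $G'$, and the Beurling transform of $-p$. The second term is bounded and the third is in $BMO$. By (3.7), $F$ lies in every $L^q_{loc}$. Finally, (3.5) shows that $X\in L^q_{loc}$ implies $X\in L^{2q/(4-q)}_{loc}$ when $2<q<4$, and we iterate. □

The next result is algebraic. We freeze $x$, so that $W$ has the form (2.1). For any function $f$ of a matrix we write $\delta f=f(X)-f(X')$, and we put $U=(X,\Pi,\Phi)$.

**Proposition 3.2.** *There are positive constants $\gamma,c,R$, depending only on $t_*$, such that if $\max\{|X|,|X'|\}\ge R$, then*

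$$\langle\delta S,\delta X\rangle+\gamma\big(\tfrac12|\delta\Phi|^2-2|\delta p|^2\big)\ge c|\delta U|^2.$$

*Proof.* From (3.2) we have $\langle\delta S,\delta X\rangle=|\delta X|^2+q(X,X')$, where

$$q(X,X')=\langle\delta\Pi,\delta B\rangle+\langle\Pi+\Pi',B(X-X')\rangle.\tag{3.8}$$

Suppose first that $\delta\Phi=0$. After one rotation of the domain we can write $X=(\lambda e_1,\mu e_2)$ and $X'=(\lambda'e_1',\mu'e_2')$. Here $e_1,e_2$ and $e_1',e_2'$ are orthonormal pairs, the coefficients are nonnegative, and $\lambda^2-\mu^2=\lambda'^2-\mu'^2$. In particular $\delta\lambda\,\delta\mu\ge0$. Put $\pi=h'(\lambda\mu)$ and $\pi'=h'(\lambda'\mu')$. Then $\Pi=\pi\,e_1\wedge e_2$ and $S-X=\pi(\mu e_1,\lambda e_2)$. Expanding $\langle\delta(S-X),\delta X\rangle$ gives

$$\begin{aligned}q={}&\delta\pi\,\delta(\lambda\mu)+(\pi+\pi')\,\delta\lambda\,\delta\mu\\&+\tfrac12(\pi\mu\lambda'+\pi'\mu'\lambda)|\delta e_1|^2+\tfrac12(\pi\lambda\mu'+\pi'\lambda'\mu)|\delta e_2|^2.\end{aligned}$$

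Since $0\le h''\le1$, the first term is at least $(\delta\pi)^2$, and $\pi\le\lambda\mu$, $\pi'\le\lambda'\mu'$. By the arithmetic-geometric mean inequality the coefficients of $|\delta e_i|^2$ are at least $\pi\pi'$. On the other hand,

$$|\delta\Pi|^2\le(\delta\pi)^2+2\pi\pi'\big(|\delta e_1|^2+|\delta e_2|^2\big).$$

Thus $q\ge\frac12|\delta\Pi|^2$ when $\delta\Phi=0$.

In general we may assume that $|X|\ge R$. By polar decomposition, $X$ is the map $z\mapsto az+b\bar z$, with $a\ge|b|$, followed by a linear isometry $O$ into $\mathbb R^L$. Then $|B|=a^2-|b|^2$, $\Phi=2a\bar b$ and $a\ge|X|/2$. Define $X''$ using the same $O$, and coefficients $a''\ge|b''|$ chosen so that $B(X'')=B(X)$ and $\Phi(X'')=\Phi(X')$. From

$$2a^2=|B|+(|B|^2+|\Phi|^2)^{1/2},\qquad2a(\bar b-\bar b'')=\delta\Phi+2(a''-a)\bar b'',$$

we obtain $2(a+a'')|a-a''|\le|\delta\Phi|$, and then $a|b-b''|\le|\delta\Phi|$. Hence $|X-X''|\le C|\delta\Phi|/R$.

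Replacing $X$ by $X''$ changes only the factor $B(X-X')$ in (3.8). Since $|\Pi|\le t_*$, the first case gives

$$q(X,X')\ge\tfrac12|\delta\Pi|^2-C|X-X''|\big(|\delta X|+|X-X''|\big).$$

Therefore

$$\langle\delta S,\delta X\rangle\ge\tfrac12|\delta X|^2+\tfrac12|\delta\Pi|^2-CR^{-2}|\delta\Phi|^2.$$

Finally, $0\le P'\le t_*h''$ on $[0,\infty)$ implies $|\delta p|\le t_*|\delta\Pi|$. We take $\gamma=1/(8t_*^2)$ and then $R$ large. □

## 4. Regularity for the Truncated Problem

This section is devoted to the following result.

**Theorem 4.1.** *Each map $u_k$ is smooth in $D$.*

We first show that $u=u_k$ is locally Lipschitz. Fix discs $D'\Subset D''\Subset D$. All discs below lie in $D''$. Constants may depend on $u$ and $D''$, but not on these discs. We write $f_r(y)$ for the mean of $f$ on $B_r(y)$, and $\|f\|_{y,r}$ for the fourth root of the mean of $|f|^4$. Put

$$a(y,r)=\|X\|_{y,r},\qquad o(y,r)=\|X-X_r(y)\|_{y,r}.$$

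Then $|X_r|\le a\le|X_r|+o$ and $|\Phi_r|\le a^2$. By Lemma 3.1 and the John–Nirenberg inequality, whenever $B_\rho(y')\subset B_r(y)$ we have

$$\|\Phi-\Phi_r(y)\|_{y,r}\le C,\qquad|\Phi_\rho(y')-\Phi_r(y)|\le C\big(1+\log(r/\rho)\big).\tag{4.1}$$

Our first lemma concerns discs on which $u$ is nearly conformal.

**Lemma 4.2.** *There exist $\theta,\sigma\in(0,\frac14)$ such that if $1+|\Phi_r(y)|\le\sigma a(y,r)^2$, then*

$$o(y,\theta r)\le\tfrac12o(y,r)+C/a(y,r).$$

*Proof.* Write $a=a(y,r)$, $o=o(y,r)$, $Y=X_r(y)$ and $\Psi=\Phi_r(y)$. We claim that for small $\sigma$ there is a constant matrix $F_0$ with

$$\|F-F_0\|_{y,r}\le C\sqrt\sigma\,o+C_\sigma/a,\tag{4.2}$$

where $C$ is independent of $\sigma$. If $o\ge a/2$, this follows from (3.7) and (4.1), with $F_0=0$.

Suppose then that $o<a/2$, so that $a/2\le|Y|\le a$. Substitute $|B|=(\frac14|X|^4-|\Phi|^2)^{1/2}$ in the right hand side of (3.6), and regard the result as a function $\mathbb F(X,\Phi)$ of independent variables. It is smooth for $X\neq0$ and $|\Phi|\le|X|^2/4$. It satisfies $\mathbb F(X,0)=0$ and $\mathbb F(tX,t^2\Phi)=t\mathbb F(X,\Phi)$. On this region, therefore,

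$$|D_X\mathbb F|\le C|\Phi|/|X|^2,\qquad|D_\Phi\mathbb F|\le C/|X|.$$

Take $F_0=\mathbb F(Y,\Psi)$, so that $|F_0|\le C\sigma a$. At points where $|X-Y|\le|Y|/2$ and $|\Phi-\Psi|\le a^2/200$, we have $|B|\ge a^2/64\ge1/(64\sigma)\ge2t_*$. Thus $F=\mathbb F(X,\Phi)$ there, and

$$|F-F_0|\le C\sigma|X-Y|+C|\Phi-\Psi|/a.$$

At all other points $a\le C|X-Y|+C|\Phi-\Psi|/a$, while (3.7) gives

$$|F-F_0|\le C\sqrt\sigma\,a+C_\sigma|\Phi-\Psi|/a.$$

Together with (4.1), these bounds prove (4.2).

Now compare $u$ with its harmonic extension on $B_r(y)$, using (3.5) and the Calderón–Zygmund estimate. Since $X,G\in L^4(D'')$, we have $r\|G\|_{y,r}\le Cr^{1/2}\le C/a$. We obtain

$$o(y,\theta r)\le C\theta\,o+C\theta^{-1/2}\big(\sqrt\sigma\,o+C_\sigma/a\big).$$

Choose first $\theta$ and then $\sigma$ small. □

**Lemma 4.3.** *For every integer $j\ge0$ we have $a(y,\theta^jr)^2\le C\big(1+j+a(y,r)^2\big)$.*

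*Proof.* Write $a_i,o_i$ for the quantities at radius $\theta^ir$. Let $A^2=C_1(1+j+a_0^2)$, with $C_1\ge1$. By (4.1), if $C_1$ is large then Lemma 4.2 applies at every $i\le j$ for which $a_i\ge A$.

Let $l\le j$ be the last index with $a_l\le A$. We may assume that $l<j$. Then $a_{l+1}\le CA$, and $o_{i+1}\le\frac12o_i+C/A$ for $l<i<j$. Hence $\sum_{l<i\le j}o_i\le CA+Cj/A\le CA$. The means of $X$ at the radii $\theta^ir$ and $\theta^{i+1}r$ differ by at most $Co_i$. It follows that $a_j\le CA$. □

We next use Proposition 3.2, together with the hole-filling method of Widman [Wi]. Put $Z=(X,\Phi)$.

**Lemma 4.4.** *There is a constant $A_0$ with the following property. Let $2\rho\le r$. Suppose that $|Z_\rho|\ge A_0$ on $B_{2r}(y)$, and that $1+a(y,t)\le\Gamma$ for $\rho\le t\le4r$. Then*

$$|Z_{\theta\rho}(y)-Z_\rho(y)|\le C\Gamma^2(\rho/r)^{c/\Gamma}.$$

*Proof.* Choose $\Xi\in W^{1,4}(D'')$ with $\Xi_{\bar z}=G'$. By (3.4) there is a complex function $v$ on $D''$ with $v_z=\Phi-\Xi$ and $v_{\bar z}=-p$. For $|\xi|\le2\rho$ we now write $\delta f(x)=f(x+\xi)-f(x)$. Then

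$$\det D\delta v\ge\tfrac12|\delta\Phi|^2-|\delta p|^2-|\delta\Xi|^2.$$

The functions $\Pi(x,X)$ and $p(x,X)$ are Lipschitz in $x$, uniformly in $X$. When both matrices have norm less than $R$, all terms in Proposition 3.2 are bounded. Hence

$$\begin{aligned}c|\delta U|^2\le{}&\langle\delta S,\delta X\rangle+\gamma\det D\delta v\\&+C\mathbf 1_{\{|X|<R\}}+C|\delta\Xi|^2+C|\xi|^2\big(1+|X(x+\xi)|^2\big).\end{aligned}\tag{4.3}$$

We also have $|\delta S|\le C(1+|X|)|\delta U|$ and $|D\delta v|\le C(|\delta U|+|\delta\Xi|+|\xi|)$.

Let $2\rho\le t\le r$. Let $\zeta$ be a cutoff function between $B_t(y)$ and $B_{2t}(y)$, and let $T$ be the annulus between these discs. For constants $c_1,c_2$ put

$$I=t^{-1}\big\|(1+|X|)|\delta u-c_1|+|\delta v-c_2|\big\|_{L^2(T)}.$$

Since $X$, $G$ and $D\Xi$ are in $L^4$, their $L^2$ norms on $B_{3t}(y)$ are at most $C\sqrt t$. Multiply (4.3) by $\zeta^2$ and integrate. For the determinant we integrate by parts. For the term containing $\delta S$ we test (3.3) with $\phi=\zeta^2(\delta u-c_1)$, and use $|\int\langle\delta G,\phi\rangle|\le C|\xi|\sqrt t\,\|D\phi\|_{L^2}$. The result is

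$$\int\zeta^2|\delta U|^2\le C\big(\|\zeta\,\delta U\|_{L^2(T)}+\rho\sqrt t\big)I+C\int\zeta^2\mathbf 1_{\{|X|<R\}}+C\rho^2t.\tag{4.4}$$

Average (4.4) over $|\xi|\le2\rho$. At a point of $B_{2r}(y)$ where $|X|<R$, the average of $|\delta U|^2$ is at least

$$\tfrac14|Z-Z_\rho|^2\ge\tfrac14(A_0-R-R^2)^2.$$

For large $A_0$, the term containing the indicator function is thus absorbed on the left.

We estimate $I$ in two ways. Put

$$\mu(t)=t+\rho^{-2}\operatorname{avg}_{|\xi|\le2\rho}\int_{B_t(y)}|\delta U|^2.$$

With $c_1=c_2=0$, Hölder's inequality gives $I\le C\Gamma^2\rho$. Hence $\mu(r)\le C\Gamma^4$. With $c_1,c_2$ equal to the means of $\delta u,\delta v$ on $T$, the Hölder and Sobolev–Poincaré inequalities give $I\le C\Gamma(\|\delta U\|_{L^2(T)}+\rho\sqrt t)$. Hence $\mu(t)\le C\Gamma(\mu(2t)-\mu(t))$, so that

$$\mu(t)\le(1-c/\Gamma)\,\mu(2t).$$

By iteration, $\mu(2\rho)\le C\Gamma^4(\rho/r)^{c/\Gamma}$. Since $|Z_{\theta\rho}(y)-Z_\rho(y)|^2\le C\mu(2\rho)$, the lemma follows. □

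**Proposition 4.5.** *The map $u$ is Lipschitz on $D'$.*

*Proof.* We will see that once the gradient reaches a large size $A$, the means of $Z$ remain large for about $A^2$ further scales. This is long enough for the slow decay in Lemma 4.4 to take over.

Fix $r_0$ with $B_{2r_0}(x_0)\subset D''$ for all $x_0\in D'$. We choose, in this order and independently of $x_0$, a small number $c_*$, a large integer $l$ and a large number $A$. In particular we require that $a(x_0,r_0)\le A$ and $l\le A^2$.

Let $x_0\in D'$ be a Lebesgue point with $|X(x_0)|>A$. Let $i_0$ be the last index with $a(x_0,\theta^{i_0}r_0)\le A$, and put

$$r_1=\theta^{i_0+l}r_0,\qquad\rho_j=\tfrac12\theta^jr_1,\qquad j_0=\lfloor c_*A^2\rfloor.$$

By Lemma 4.3, $a(x_0,r_1)\le CA$. A second application gives

$$a(y,t)^2\le C(A^2+j)\qquad\text{for }y\in B_{\rho_0}(x_0),\ \rho_j\le t\le\rho_0.\tag{4.5}$$

We claim that

$$|Z_{\rho_j}(y)|\ge A/2\qquad\text{for }y\in B_{\rho_0}(x_0),\ 0\le j\le j_0.\tag{4.6}$$

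If $|\Phi_{r_1}(x_0)|\ge\sigma A^2/16$, then (4.1) gives $|\Phi_{\rho_j}(y)|\ge\sigma A^2/32$, which proves the claim.

Otherwise, by (4.1), the mean of $\Phi$ has modulus at most $\sigma A^2/4-1$ on all the discs in (4.6), and on the discs $B_{\theta^ir_0}(x_0)$ with $i_0\le i\le i_0+l$. Lemma 4.2 thus applies on any of these discs for which $a\ge A/2$. Applying it at $x_0$ for $i_0<i<i_0+l$, we find

$$o(x_0,r_1)\le C2^{-l}A+C/A.$$

Since $a(x_0,r_1)>A$, it follows that $|X_{r_1}(x_0)|\ge3A/4$. As long as $|X_{\rho_i}(y)|\ge A/2$ for $i<j$, we may continue to apply the lemma at $y$. This gives

$$|X_{\rho_j}(y)-X_{r_1}(x_0)|\le C\,o(x_0,r_1)+Cj/A\le A/4.$$

Thus (4.6) follows by induction on $j$.

For $j\ge j_0$ put $t_j=r_1/4+2r_1\sum_{i\ge j}\theta^{i/2}$, so that $t_{j_0}\le\rho_0$ when $A$ is large. Suppose that $|Z_{\rho_j}|\ge A_0$ on $B_{t_j}(x_0)$. For $y\in B_{t_{j+1}}(x_0)$ we apply Lemma 4.4 with $\rho=\rho_j$ and $r=\theta^{j/2}r_1$. By (4.5) we may take $\Gamma=C\sqrt j$. Therefore

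$$|Z_{\rho_{j+1}}(y)-Z_{\rho_j}(y)|\le Cje^{-c\sqrt j}.$$

For large $A$, the sum of the right hand sides over $j\ge j_0$ is at most $1$, and $A/2-1\ge A_0$. Starting from (4.6), we see by induction that the estimate holds for all $j\ge j_0$. Hence $|X(x_0)|\le|X_{\rho_{j_0}}(x_0)|+1\le CA$, by (4.5). □

We now study the blow-ups of $u$. For $W$ as in (2.1), let $\mathcal M$ be the class of Lipschitz maps $v:\mathbb R^2\to\mathbb R^n$ which minimize $\int W(Dv)$ on every disc.

**Lemma 4.6.** *Let $v_i\to v$ locally uniformly, with uniformly bounded gradients. Suppose either that $v_i\in\mathcal M$, or that $v_i(x)=r_i^{-1}(u(x_i+r_ix)-u(x_i))$ with $r_i\to0$ and $x_i\to x_\infty\in D$. Then $v\in\mathcal M$, and $Dv_i\to Dv$ in $L^2_{loc}$. In the second case $W$ is frozen at $x_\infty$, and $\mathbb R^n=T_{u(x_\infty)}N$.*

*Proof.* Let $\phi$ be a Lipschitz map into $\mathbb R^n$ with support in $B_{r'}$, and let $\zeta$ be a cutoff function between $B_{r'}$ and $B_r$. Compare $v_i$ with $v_i+\zeta(v-v_i)+\phi$. In the second case we project this map to the rescaled copy of $N$. The differential of the projection tends to the orthogonal projection onto $\mathbb R^n$, and the rescaled contributions of $V$ and $\mathcal P$ change by $O(r_i)$. In both cases we obtain

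$$\limsup\int_{B_r}W(Dv_i)\le\int_{B_r}W(Dv+D\phi)+C|B_r\setminus B_{r'}|.$$

Let $r'\to r$. Since $\int h(|B|)$ is lower semicontinuous, the choice $\phi=0$ gives convergence of the Dirichlet integrals, and hence strong convergence. General $\phi$ then gives minimality, by density. □

The next lemma carries the strong maximum principle for $e$ across the singular set.

**Lemma 4.7.** *Let $v\in\mathcal M$ satisfy $e\le M$ almost everywhere. If $e=M$ at a regular point, then $v$ is affine.*

*Proof.* By Proposition A.1(ii), $\exp(e)$ is subharmonic near that point. Hence $e=M$ on a disc, and by the same proposition $v$ is affine there. After translating and scaling, $v(x)=Yx$ on $B_1$. It suffices to show that $v(x)=Yx$ on $B_{1+c}$ for some $c>0$ depending only on $Y$ and $W$, since this step can be repeated.

Put $\phi=v-Yx$ and $b=M-e\ge0$. Let $T$ be the unit tangent to $\partial B_r$. The stress-energy tensor $eI-\operatorname{cof}(Dv^TDv)$ is divergence free. Testing with radial vector fields gives, for almost every $r$,

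$$r\int_{\partial B_r}\big(e-|\partial_Tv|^2\big)=\int_{B_r}\big(2e-|Dv|^2\big).$$

Subtract the same identity for $Yx$. The terms linear in $\phi$ cancel after an integration by parts, and we are left with

$$r\int_{\partial B_r}\big(b+|\partial_T\phi|^2\big)=\int_{B_r}\big(2b+|D\phi|^2\big).\tag{4.7}$$

Let $1<r<2$, and let $\psi$ be the harmonic extension of $\phi|_{\partial B_r}$. The function $f(Z)=W(Y+Z)-W(Y)-\langle DW(Y),Z\rangle$ satisfies $|Df(Z)|\le C|Z|$. By (2.2),

$$\tfrac12\int_{B_r}|D\phi-D\psi|^2\le\int_{B_r}f(D\phi-D\psi)\le\int_{B_r}f(D\phi)+C\int_{B_r}|D\psi|\big(|D\phi|+|D\psi|\big).$$

By minimality, $\int f(D\phi)\le\int f(D\psi)$. It follows that

$$\int_{B_r}|D\phi|^2\le C\int_{B_r}|D\psi|^2\le C\|\phi\|_{L^2(\partial B_r)}\|\partial_T\phi\|_{L^2(\partial B_r)}.$$

Since $\phi$ vanishes on $B_1$, we have $\int_{\partial B_r}|\phi|^2\le2(r-1)\int_{B_r}|D\phi|^2$. Therefore

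$$\int_{B_r}|D\phi|^2\le C(r-1)\int_{\partial B_r}|\partial_T\phi|^2.\tag{4.8}$$

When $C(r-1)\le\frac12$, (4.7) and (4.8) give

$$r\int_{\partial B_r}\big(b+\tfrac12|\partial_T\phi|^2\big)\le2\int_{B_r}b.$$

Thus $r^{-2}\int_{B_r}b$ is nonincreasing in this range. It vanishes at $r=1$, so $b=0$. Then $\partial_T\phi=0$, and (4.8) gives $\phi=0$. □

**Proposition 4.8.** *Every map in $\mathcal M$ is affine.*

*Proof.* Let $v\in\mathcal M$, and let $M$ be the essential supremum of $e$. Take $\varepsilon$ from Proposition 2.2 with $\Lambda^2=2M$.

We claim that there is $\eta>0$ with the following property. If $w\in\mathcal M$ has $e\le M$, and the mean of $e$ on a disc is at least $M-\eta$, then the mean square oscillation of $Dw$ on that disc is less than $\varepsilon$. If not, scaling and Lemma 4.6 produce a nonaffine map in $\mathcal M$ with $e\le M$, and with $e=M$ almost everywhere on $B_1$. This contradicts Lemma 4.7.

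Choose regular points $x_i$ of $v$ with $e(x_i)\to M$. Suppose that for infinitely many $i$ the mean of $e$ on some disc $B_{r_i}(x_i)$ equals $M-\eta$. Rescale these discs to $B_1$ and pass to a limit $w\in\mathcal M$. By Proposition 2.2 the convergence is smooth near the origin. Thus the origin is a regular point of $w$ at which $e=M$, and $w$ is affine by Lemma 4.7. But the mean of $e$ on $B_1$ for $w$ is $M-\eta$, a contradiction.

For some $i$, therefore, the mean of $e$ on $B_r(x_i)$ exceeds $M-\eta$ for all $r$. Proposition 2.2 gives $|D^2v|\le C/r$ on $B_{r/2}(x_i)$, and we let $r\to\infty$. □

We can now prove Theorem 4.1.

*Proof.* By Proposition 4.5, Lemma 4.6 and Proposition 4.8, every blow-up sequence of $u$ with centers in a compact subset of $D$ has a subsequence which converges strongly to a linear map. Hence $Du\in VMO_{loc}$.

The difference quotient $w=|\xi|^{-1}(u(\cdot+\xi)-u)$ satisfies, by (3.3),

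$$\operatorname{div}(\mathbb A_\xi Dw)=\operatorname{div}F_\xi,\qquad\mathbb A_\xi=\int_0^1D^2_XW(x,Du+t\,\delta Du)\,dt,$$

where $F_\xi$ is locally bounded, uniformly in $\xi$. The coefficients satisfy the Legendre–Hadamard condition with constant $1$. Locally they are uniformly bounded and have a common $VMO$ modulus. The interior $L^q$ estimate for such systems [DK] bounds $\|Dw\|_{L^q}$ by the $L^q$ norms of $w$ and $F_\xi$ on a larger disc, for every $q<\infty$. Thus $u\in W^{2,q}_{loc}\subset C^{1,\alpha}_{loc}$, and Schauder theory [G] shows that $u$ is smooth. □

## 5. The Gradient Estimate

In this section all constants are independent of $k$. The next proof follows the principle of Carleman [C], that a subsolution which is positive only on a thin set must grow rapidly.

**Proposition 5.1.** *There is $\varepsilon_0>0$, independent of $k$ and $D$, such that if $\int_De_k\,dA\le\varepsilon_0$, then $|du_k|\le C(D')$ on each disc $D'\Subset D$.*

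*Proof.* We drop the index $k$ and put $\tilde e=e-\mathcal V(x,u)$. The 1-form $m$ of Proposition A.1 equals $d\tilde e+\omega$, where $\omega=d_x\mathcal V$ is bounded. Since $J\le s$, that proposition gives

$$\operatorname{div}\Big(\frac ms\Big)\ge-\frac{|m|^2}{2s^2}-C(1+J)\qquad\text{where }s\ge1.\tag{5.1}$$

Let $D'\Subset D''\Subset D$. It suffices to bound the maximum of $\operatorname{dist}(x,\partial D'')^{10}\,\tilde e(x)$ on $D''$. Suppose that this maximum is large. Take a maximum point as origin, and put $M=\tilde e(0)$ and $\rho=M^{-1/10}$. Then $M$ is large, and $\rho\le\frac1{20}\operatorname{dist}(0,\partial D'')$. Hence $\tilde e\le2M$ on $B_\rho$.

Let $\Omega=B_\rho\cap\{\tilde e>M/2\}$. On $\Omega$ we have $M/4\le e\le3M$, so

$$|\Omega|\le4\varepsilon_0/M.$$

Let $\tau$ be as in Lemma 2.1. Then $\sqrt M\le\tau\le M$, and on $\Omega$ we have $J\le c_0\tau$ and $\tau/c_0\le s\le3M$. Put

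$$\kappa=4c_0/\tau,\qquad f=\exp(\kappa\tilde e),\qquad f_0=\exp(\kappa M/2),\qquad\Lambda(r)=\sup_{B_r}f.$$

Since $\kappa M\ge4$, for $r\le\rho$ we have

$$4f_0\le\exp(\kappa M)\le\Lambda(r)\le\exp(2\kappa M).\tag{5.2}$$

On $\Omega$ we have $\kappa s\ge4$ and $\langle d\tilde e,m\rangle\ge\frac12|m|^2-C$. Thus (5.1) gives $\operatorname{div}(fm/s)\ge-C\tau f$. Multiplying by $\kappa$,

$$\operatorname{div}\big(s^{-1}(df+\kappa f\omega)\big)\ge-Cf\qquad\text{on }\Omega.\tag{5.3}$$

After a change of $C$, this holds also for the euclidean metric, which we use from now on.

We first show that if $\varepsilon_0\le\frac18$ is small enough, then

$$\sup_{\partial B_r}f\ge\tfrac12\Lambda(r)\qquad\text{for }r\le\rho.\tag{5.4}$$

Write $\Lambda=\Lambda(r)$, and let $t\ge t_0=\max\{f_0,\sup_{\partial B_r}f\}$. Put $w=(f-t)_+$ on $B_r$, and let $\mu(t)=|\{w>0\}|$ and $I(t)=\int w$. The Sobolev inequality gives $I\le C\mu\|dw\|_{L^2}$. Test (5.3) with $w$, and use $1\le s\le3M$ and $\kappa^2\le C/M$. We find

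$$\|dw\|_{L^2}^2\le C\Lambda^2\mu+CM\Lambda\mu\|dw\|_{L^2}.$$

Since $M\mu\le1$, it follows that $\|dw\|_{L^2}\le C\Lambda(M\mu)^{1/2}$. Thus $I\le K\mu^{3/2}$, where $K=C\Lambda\sqrt M$. As $I'=-\mu$, integration shows that $I$ vanishes at $t=t_0+3K|\Omega|^{1/2}$. Hence $\Lambda\le t_0+C\sqrt{\varepsilon_0}\,\Lambda$. Together with (5.2) this proves (5.4).

Now let $l=\lceil4\kappa M\rceil$ and $d=\rho/(6l)$. Divide $B_\rho\setminus B_{\rho/2}$ into $l$ annuli of width $3d$. At least half of them meet $\Omega$ in a set of area at most $\alpha=1/(Ml)$. Let $\{r<|x|<r+3d\}$ be one of these, and let $T$ be its middle third. Test (5.3) with $\zeta^2(f-f_0)_+$, where $\zeta$ is a cutoff function supported in the annulus and equal to $1$ on $T$. This gives

$$\int_{\Omega\cap T}|df|^2\le CM\alpha\Big(\frac1{\tau d^2}+1\Big)\Lambda(r+3d)^2.$$

On the other hand, at least half of the circles in $T$ meet $\Omega$ in a set of length at most $2\alpha/d=12/(M\rho)<\pi\rho$. On such a circle $(f-f_0)_+$ vanishes somewhere. By (5.2) and (5.4) it also attains the value $\Lambda(r)/4$. The Schwarz inequality on these circles gives

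$$\int_{\Omega\cap T}|df|^2\ge\frac{d^2}{64\alpha}\Lambda(r)^2.$$

Since $l\le CM/\tau\le C\sqrt M$, the two estimates yield

$$\frac{\Lambda(r)^2}{\Lambda(r+3d)^2}\le C\Big(\frac{l^2}{\tau M\rho^4}+\frac1{M\rho^2}\Big)\le CM^{-1/10}.$$

If $M$ exceeds a fixed constant, $\log\Lambda$ therefore increases by at least $1$ across each of these annuli. Hence $\log\Lambda(\rho)\ge\kappa M+l/2\ge3\kappa M$. This contradicts (5.2). □

**Proposition 5.2.** *If $\int_De_k\,dA\le\varepsilon_0$ for all $k$, then every derivative of $u_k$ is locally bounded in $D$, uniformly in $k$.*

*Proof.* On a given $D'\Subset D$ we have $J<k$ for large $k$. There $u_k$ solves (1.1), with $V$ replaced by $\mathcal V$. By Schauder theory it suffices to bound the second derivatives.

If they are not locally bounded, we maximize $\operatorname{dist}(x,\partial D')|D^2u_k|$ for a suitable $D'$, and dilate domain and target about the maximum points by the factor $|D^2u_k|$. The rescaled maps have locally bounded first and second derivatives. By Schauder theory a subsequence converges smoothly. The limit $v:\mathbb R^2\to\mathbb R^n$ solves (1.1) with $V=0$, has bounded gradient, and satisfies $|D^2v(0)|=1$.

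By Proposition A.1(ii), $\exp(e)$ is a bounded subharmonic function on the plane. It is therefore constant, and the same proposition gives $D^2v=0$. This is a contradiction. □

## 6. Existence

In this section $\Sigma$ is closed. By [ScU], a map in $W^{1,2}(\Sigma,N)$ is a strong limit of smooth maps, and all smooth maps sufficiently close to it are homotopic. This defines its homotopy class.

**Lemma 6.1.** *There is $a_0>0$ such that every Lipschitz map $S^2\to N$ of area less than $a_0$ is null homotopic.*

*Proof.* We argue as Schoen and Wolfson do in [SW, Lemma 5.1, Propositions 5.4 and 5.5]. By Morrey's lemma on almost conformal parametrizations, the map can be reparametrized to have Dirichlet energy less than $2a_0$. A sphere of sufficiently small energy is null homotopic [SaU]. □

**Proposition 6.2.** *Suppose that $w_i\rightharpoonup w$ in $W^{1,2}(\Sigma,N)$ and that $E(w_i)$ is bounded. Then $w_i$ is homotopic to $w$ for large $i$.*

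*Proof.* It suffices to prove this along a subsequence. Choose smooth maps $v_i$ homotopic to $w_i$, and $v_i'$ homotopic to $w$, with $v_i-w_i\to0$ and $v_i'\to w$ in $W^{1,2}$. The area elements of $w_i$ and $w$ are bounded in $L^2$. On each face of a sufficiently fine triangulation, therefore, $v_i$ and $v_i'$ have area less than $a_0/3$ for large $i$.

By the theorems of Fubini and Fatou (compare [Wh]), we may perturb the triangulation and pass to a subsequence so that on the 1-skeleton both maps have bounded energy and $v_i-v_i'\to0$ uniformly. On the 1-skeleton they are then joined by a geodesic homotopy whose area tends to zero. Over each face, this homotopy together with $v_i$ and $v_i'$ forms a sphere of area less than $a_0$. By Lemma 6.1 the homotopy extends over the face. □

**Corollary 6.3.** *Each homotopy class contains a minimizer of $E$ in $W^{1,2}(\Sigma,N)$, and every such minimizer is locally minimizing.*

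*Proof.* Existence follows from lower semicontinuity and Proposition 6.2. If a minimizer $u$ were not locally minimizing, there would be maps $w_i$ with $E(w_i)<E(u)$ which agree with $u$ outside discs shrinking to a point. Then $w_i\rightharpoonup u$, so $w_i$ is homotopic to $u$ for large $i$. This is impossible. □

## 7. Main Results

Combining the approximation of Section 2 with Theorem 4.1 and the estimates of Section 5, we obtain:

**Theorem 7.1.** *Let $\Sigma$ be a Riemannian surface, let $N$ be a closed Riemannian manifold, and let $V$ be a smooth function on $N$. Then every locally minimizing map $u:\Sigma\to N$ for the Skyrme energy $E$ is smooth. If the metrics and $V$ are real analytic, then so is $u$.*

*Proof.* About a given point choose a disc $D$ on which $u$ minimizes, so small that $E(u,D)+\sup|V|\operatorname{Area}(D)\le\varepsilon_0$. The maps $u_k$ are smooth by Theorem 4.1. By Lemma 2.3 they satisfy the hypothesis of Proposition 5.2 and converge to $u$ in $L^2$. The convergence is therefore smooth on compact subsets of $D$, and $u$ is smooth. The last statement is Morrey's analyticity theorem [M] for the elliptic system (1.1). □

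Together with Corollary 6.3 this gives:

**Theorem 7.2.** *If $\Sigma$ is closed, then every homotopy class of maps from $\Sigma$ to $N$ contains a smooth map which minimizes $E$ among all $W^{1,2}$ maps in the class. Every minimizer in the class is smooth.*

Finally we consider maps $u:\mathbb R^2\to S^2$ of finite energy, with $V\ge0$. Their degree is the integral of the signed area element, divided by $4\pi$.

**Corollary 7.3.** *A map $u:\mathbb R^2\to S^2$ which minimizes $E$ among finite energy maps of the same degree is a smooth solution of (1.1). It is real analytic if $V$ is.*

*Proof.* Let $D$ be a small disc, and let $w$ agree with $u$ outside $D$, with $E(w,D)\le E(u,D)$. The restrictions of $u$ and $w$ to $D$ fit together to form a $W^{1,2}$ map $S^2\to S^2$. Its area is less than $4\pi$ if $D$ is small enough. Its degree is an integer, and hence is zero. Thus $w$ has the same degree as $u$, and $E(w)\ge E(u)$. So $u$ is locally minimizing, and Theorem 7.1 applies. □

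## Appendix A. The Bochner Formula

Let $h$ be smooth and even, with $0\le h''\le1$. Let $u:\Sigma\to N$ be a smooth critical point of $\int(s+h(J)+\mathcal V(x,u))\,dA$. Write $\mathcal V'$ for the gradient of $\mathcal V$ along $N$, and put

$$e=s+P(J),\qquad m=de-\langle\mathcal V',du\rangle.$$

**Proposition A.1.** *(i) There is a constant $C$, depending only on bounds for $\mathcal V'$ and for the curvatures of $\Sigma$ and $N$, such that*

$$s\operatorname{div}m-\langle ds,m\rangle\ge-\tfrac12|m|^2-Cs(1+s+J^2).$$

*(ii) If $\Sigma$ and $N$ are flat and $\mathcal V=0$, then $\Delta e\ge-\frac12|de|^2$. Moreover, $\nabla du=0$ on any open set where $e$ is constant.*

*Proof.* Fix a point. Choose normal coordinates on $\Sigma$ in which $u_1=\lambda_1e_1$ and $u_2=\lambda_2e_2$ at that point, with $\lambda_i\ge0$ and $e_1,e_2$ orthonormal. Then $J=\lambda_1\lambda_2$ and $2s=\lambda_1^2+\lambda_2^2$. Write $u_{ij}$ for the covariant Hessian, $u_{ij}^l=\langle u_{ij},e_l\rangle$, and $\perp$ for the component orthogonal to $e_1,e_2$. Put $\eta=h''(J)$ and $w=h'(J)/J$, with $w=\eta$ when $J=0$.

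The bivector $\Pi=\nabla H(u_1\wedge u_2)$ satisfies

$$\nabla_i\Pi=\eta J_i\,e_1\wedge e_2+w\big(\lambda_2u_{1i}^\perp\wedge e_2+\lambda_1e_1\wedge u_{2i}^\perp\big),\qquad J_i=\lambda_2u^1_{1i}+\lambda_1u^2_{2i}.$$

By (3.2) and the symmetry of the Hessian, the Euler–Lagrange equation is therefore

$$(1+w\lambda_2^2)u_{11}^\perp+(1+w\lambda_1^2)u_{22}^\perp=\mathcal V'^\perp,\tag{A.1}$$

$$u^1_{11}+u^1_{22}+\eta\lambda_2J_1=\mathcal V_1,\qquad u^2_{11}+u^2_{22}+\eta\lambda_1J_2=\mathcal V_2,\tag{A.2}$$

where $\mathcal V_l=\langle\mathcal V',e_l\rangle$. Since $\partial_iP(J)=\eta JJ_i$, (A.2) gives $m=ds-\langle u_{11}+u_{22},du\rangle$. The usual Bochner formula for $\Delta s$ then gives

$$\operatorname{div}m=2|u_{12}|^2-2\langle u_{11},u_{22}\rangle+2K_\Sigma s-2K_N(e_1,e_2)J^2.\tag{A.3}$$

By (A.1), the normal components contribute at least $-\frac12|\mathcal V'|^2$ to (A.3). When $\mathcal V'=0$ their contribution is positive unless they all vanish.

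The components along $e_1,e_2$ fall into two groups which are exchanged by interchanging the indices $1$ and $2$. We treat the group

$$x=u^1_{11},\qquad y=u^1_{22},\qquad z=u^2_{12}.$$

It contributes $2(z^2-xy)$ to (A.3). With $b=1+\eta\lambda_2^2$ we have

$$s_1=\lambda_1x+\lambda_2z,\qquad m_1=\lambda_2z-\lambda_1y,\qquad bx+y+\eta Jz=\mathcal V_1,\tag{A.4}$$

the last equation being (A.2).

To prove (i), put $\nu=\lambda_1z+\lambda_2y$. Direct expansion gives

$$2s(z^2-xy)-s_1m_1=(\lambda_1z-\lambda_2x)\nu.$$

By (A.4),

$$b(\lambda_1z-\lambda_2x)=\nu-\lambda_2\mathcal V_1+2\eta\lambda_2^2\lambda_1z.$$

We may assume that $s>0$. Since $2sz=\lambda_1\nu+\lambda_2m_1$, we have

$$2\lambda_1z\nu=\frac{\lambda_1^2\nu^2+\lambda_1\lambda_2\nu m_1}{s}\ge-\frac{\lambda_2^2m_1^2}{4s}\ge-\frac{m_1^2}2.$$

It follows that

$$(\lambda_1z-\lambda_2x)\nu\ge\frac1b\Big(\nu^2-\lambda_2\mathcal V_1\nu-\frac12\eta\lambda_2^2m_1^2\Big)\ge-\frac12m_1^2-\frac12s\mathcal V_1^2.$$

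Adding the corresponding inequality for the second group, and the remaining terms of (A.3), proves (i).

To prove (ii), set $\mathcal V_1=0$ in (A.4). This gives

$$z^2-xy=z^2+\frac{y^2}b+\frac\eta b\,\lambda_2z(\lambda_2z-m_1)\ge z^2+\frac{y^2}b-\frac{m_1^2}4.$$

Since $m=de$ in this case, we obtain $\Delta e\ge-\frac12|de|^2$. Where $e$ is constant, all contributions to (A.3) are nonnegative and their sum is zero. Hence the normal components vanish and $y=z=0$, and then $x=0$ by (A.4). The same holds for the second group. □
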